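\documentclass[12pt,leqno,oneside,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{remark}[para]{Remark}
\newtheorem{definition}[para]{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\numberwithin{equation}{para}

\newcommand\HH{{\mathbb H}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\isomplus{\mathop{{\rm Isom}_+}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\arcsinh}{arcsinh}

\begin{document}

\title[Universal and Generic Margulis Numbers]{Universal and Generic Margulis Numbers for Hyperbolic $3$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every orientable hyperbolic $3$-manifold admits $0.62$ as a Margulis number. With at most finitely many exceptions, each of them closed and of volume less than $3$, one may replace $0.62$ by the optimal Margulis number $0.7744\ldots$ of the Weeks manifold.
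\end{abstract}

\maketitle

\section{Introduction}

Let $M=\HH^3/\Gamma$ be an orientable hyperbolic $3$-manifold, so that $\Gamma\le\isomplus(\HH^3)$ is discrete and torsion-free. I will write $d$ for the distance in $\HH^3$.

\begin{definition}
A number $\mu>0$ is a {\it Margulis number} for $M$ if two elements $x,y\in\Gamma$ must commute whenever $\max(d(P,xP),d(P,yP))<\mu$ for some $P\in\HH^3$. If $\Gamma$ is non-abelian, the largest such number is the {\it optimal Margulis number} $\mu(M)$.
\end{definition}

Let $\mu_W$ be the optimal Margulis number of the Weeks manifold. Goerner, Haraway, Hoffman and Trnkova \cite{ghht} have shown that $\mu_W=0.774426\ldots$. The goal of this paper is the following theorem, whose proof is completed in Section \ref{proof section}.

\begin{theorem}\label{main}\
\begin{enumerate}
\item Every orientable hyperbolic $3$-manifold admits $0.62$ as a Margulis number.
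\item Every orientable hyperbolic $3$-manifold of volume at least $3$ admits $0.78$ as a Margulis number.
\item The orientable hyperbolic $3$-manifolds that do not admit $\mu_W$ as a Margulis number form a finite, possibly empty, set of isometry classes. Each of them is closed and has volume less than $3$.
\end{enumerate}
\end{theorem}

Let $\mu_3$ denote the {\it Margulis constant}, the infimum of $\mu(M)$ over all orientable hyperbolic $3$-manifolds with non-abelian fundamental group. The theorem shows that
$$0.62\le\mu_3\le\mu_W=0.774426\ldots,$$
and that the infimum is attained by a closed manifold of volume less than $3$.

The best published lower bound for $\mu_3$ that I know of is Meyerhoff's $0.104$ \cite{meyerhoff}. Culler and Shalen \cite{haken} obtained $0.286$ for Haken manifolds and $0.292$ for manifolds with positive first Betti number. Shalen \cite{generic} deduced that $0.29$ is a Margulis number outside a finite set of closed manifolds. Assertion (1) shows that this set is empty, and Assertion (3) raises his constant to $\mu_W$. It follows from Shalen's paper \cite{small} that a manifold with $\mu(M)<0.29$ would have volume at most $52.78$, and Futer, Purcell and Schleimer \cite{fps} bounded its systole from below. (The numerical upper bound $0.616$ reported in \cite{generic} appears to be off by a factor of two; see \cite[Section 1.1]{ghht}.)

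Conjecture 1.1.4 of \cite{ghht} asserts that $\mu_3=\mu_W$. According to that paper, the upper bound was also found by Futer, Gabai and Yarmola in unpublished work, which I have not seen. Theorem \ref{main} proves the conjectured inequality $\mu(M)\ge\mu_W$ for all non-compact manifolds, for all manifolds of volume at least $3$, and for all but finitely many of the rest. I have not been able to rule out these last exceptions, so the conjecture itself is not proved here. Nor do I claim that $\mu_W$ is the best constant in Assertion (3).

Most of the work goes into the following estimate.

\begin{theorem}\label{volume}
Let $x$ and $y$ be non-commuting elements generating a discrete, torsion-free group $\Gamma\le\isomplus(\HH^3)$. Suppose that $\max(d(P,xP),d(P,yP))\le\mu$ for some $P\in\HH^3$. If $\mu=0.62$ then $\vol(\HH^3/\Gamma)<1.014$. If $\mu=0.78$ then $\vol(\HH^3/\Gamma)<3$.
\end{theorem}

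These bounds are within reach of the classification of low-volume manifolds by Gabai, Haraway, Meyerhoff, N.~Thurston and Yarmola \cite{ghmty}, and the Margulis numbers of the manifolds that remain are treated in \cite{ghht}. Both papers use rigorous computer calculations. Theorem \ref{volume} does not depend on them, and the numerical work in its proof can be checked with a calculator.

The starting point is the strategy of \cite{small}, which builds on work of Cooper \cite{cooper} and of Agol and Liu \cite{al}. There a packing argument produces a short relation between $x$ and $y$, and a disk spanning that relation bounds the volume. I will run these two steps together. The disk spanning a shortest relation forces a definite amount of volume to lie near the loops representing $x$ and $y$, and this volume, rather than that of a small ball, is what gets packed. I will also use a harmonic base point. At such a point the mean of $\cosh d$ over a ball in the free group can be computed exactly, and it is far smaller than the triangle inequality would suggest.

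\section{Preliminaries}\label{prelim}

I will write $\bar g$ for $g^{-1}$, and $t_+$ for $\max(t,0)$.

\begin{para}\label{facts}
Let $\Gamma\le\isomplus(\HH^3)$ be discrete and torsion-free. Two non-trivial elements of $\Gamma$ have the same fixed points at infinity if they commute, and have no common fixed point otherwise. This has the following standard consequences.
\begin{itemize}
\item Every abelian subgroup fixes a point at infinity.
\item If $g^n$ commutes with $h$ for some $n\ne0$, then so does $g$. In particular $g^2=h^2$ implies $g=h$.
\item If $g$ commutes with $hg\bar h$, then it commutes with $h$. In particular no $g\ne1$ is conjugate in $\Gamma$ to $\bar g$.
\end{itemize}
If $x,y\in\Gamma$ do not commute, there is a half-turn of $\HH^3$ conjugating $x$ to $\bar x$ and $y$ to $\bar y$, as J{\o}rgensen observed \cite{jor2}. Hence a word in $x$ and $y$ which is trivial in $\Gamma$ remains trivial when it is written backwards. By a {\it relation} between $x$ and $y$ I will mean a non-empty, cyclically reduced word which is trivial in $\Gamma$.
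\end{para}

The next statement collects the known results on volumes and Margulis numbers that will be used.

\begin{theorem}\label{known}
Let $M$ be an orientable hyperbolic $3$-manifold.
\begin{enumerate}
\item If $\vol M=\infty$ then $\log3$ is a Margulis number for $M$.
\item If $M$ is non-compact and $\vol M\le3.07$, then $M$ is one of fourteen manifolds of the cusped SnapPy census. If $M$ is closed and $\vol M<1.014$, then $M$ is the Weeks manifold or the Meyerhoff manifold.
\item Of these sixteen manifolds, the Weeks manifold is the one with the smallest optimal Margulis number.
\end{enumerate}
\end{theorem}

\begin{proof}
Assertion (1) follows from the $\log 3$ Theorem of Culler and Shalen \cite{paradoxical} together with the tameness and density theorems; see \cite[Theorem 1.5(3)]{fps}. Assertion (2) is contained in the two classification theorems for low volume stated in \cite[Section 1]{ghmty}. Assertion (3) is contained in \cite[Theorem 1.1.2]{ghht}. The one census manifold omitted from that theorem, Vol3, is closed and has volume greater than $1.014$.
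\end{proof}

\begin{proposition}\label{nine}
Let $x$ and $y$ be non-commuting elements of a discrete, torsion-free subgroup of $\isomplus(\HH^3)$. Every relation between them contains at least four letters $x^{\pm1}$ and at least four letters $y^{\pm1}$, and has length at least $9$.
\end{proposition}

\begin{proof}
I will use \ref{facts} freely, along with the fact that $(x,yx^k)$ is also a non-commuting pair for every $k$. Two observations will be needed.

(a) {\it Suppose that $ux^pvx^q=1$, where $u$ is a palindrome and $v$ is either $y^n$ with $n\ne0$ or $y^ex^ky^e$ with $e=\pm1$. Then $p=q$.} Indeed, reversing the word gives $x^pvx^q=x^qvx^p$, so that $x^{p-q}$ commutes with $v$. But $x$ commutes neither with $y^n$ nor with $(y^ex^k)^2$.

(b) {\it If $n\ne0$ and $m+n\ne0$, then $y^mx^py^nx^q\ne1$.} Otherwise $p=q$ by (a), so that $(x^py^n)^2=y^{n-m}$. Then $x^py^n$ commutes with $y$. Hence $p=0$ and $y^{m+n}=1$, which is absurd.

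A relation clearly has at least two letters $y^{\pm1}$. If it has exactly two, then up to inversion and cyclic permutation it is $yx^ayx^b$ or $yx^a\bar yx^b$. These are excluded by (b) and \ref{facts}. If it has exactly three, we may take it to be $yx^ayx^by^{\pm1}x^c$. In terms of $y'=yx^a$ this has the form $(y')^2x^p(y')^{\pm1}x^q$, which is excluded by (b). By symmetry, the first assertion follows.

Now let $w$ be a relation of length $8$, so that it has four letters of each kind. I claim that the exponent sum of $y$ in $w$ is $\pm2$. If not, then up to inversion and cyclic permutation the signs of the letters $y^{\pm1}$ follow one of three patterns.

If the pattern is $++++$, write $w=yx^ayx^byx^cyx^d$. Two applications of (a) give $b=d$ and $a=c$. Then $yx^ayx^b=1$, which contradicts (b).

If it is $+-+-$, then $w$ gives a relation of length $4$ between the non-commuting elements $x$ and $yx\bar y$. This contradicts the first assertion.

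If it is $++--$, write $w=(yx^by)x^c(\bar yx^d\bar y)x^a$ with $a,c\ne0$. By (a) we have $a=c$. Since $x^a$ is not conjugate to its inverse, $b+d\ne0$. Hence $|a|=1$ and $b+d=\pm2$. The substitution $y\mapsto yx^k$ changes $(b,d)$ to $(b+k,d-k)$. After such a substitution, and after inverting $x$ if necessary, we have $a=1$ and $b=d=\pm1$. If $b=1$ then $(yx)^2(\bar yx)^2=1$, so that $yx=\bar xy$. If $b=-1$ then $y$ commutes with $\bar xyx$. Both conclusions contradict \ref{facts}.

This proves the claim, which applies equally to $x$. We may therefore write $w=yx^ayx^byx^c\bar yx^d$ with $c,d\neq0$, and $(a,b)\ne(0,0)$ by (b). The substitution $y\mapsto yx^k$ changes $(a,b,c,d)$ to $(a+k,b+k,c,d)$. For one of the choices $k=\pm1$ it does not increase the length, and so it gives another relation of length $8$. But it changes the exponent sum of $x$ by $2$, and this contradicts the claim.
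\end{proof}

A statement of the following kind underlies the volume bound in \cite{small}, and the idea goes back to Jaco and Shalen \cite[Theorem VI.4.1]{js}. I include a proof of the form needed here.

\begin{proposition}\label{complement}
Let $M$ be an orientable hyperbolic $3$-manifold of finite volume, and let $X\subset M$ be compact and path connected. Suppose that two elements of $\pi_1(X)$ satisfy a relation in $\pi_1(X)$, and that their images in $\pi_1(M)$ do not commute. Then the fundamental group of each component of $M-X$ has abelian image in $\pi_1(M)$.
\end{proposition}

\begin{proof}
Call a connected subset of $M$ {\it small} if its fundamental group has abelian image in $\pi_1(M)$. If the conclusion fails, then by thickening a graph we find a handlebody $H\subset M-X$ which is not small. Its genus is at least $2$. Let $N$ be obtained from $M$ by removing the interior of $H$ and open cusp neighborhoods disjoint from $X\cup H$. Then $N$ is compact, and it is irreducible because $H$ lies in no ball. The two given elements generate a torsion-free subgroup $\Lambda$ of $\pi_1(N)$ whose image in $\pi_1(M)$ is non-abelian. Since the free group of rank $2$ is Hopfian, $\Lambda$ is not free. By Grushko's theorem it is freely indecomposable.

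By Scott's core theorem \cite{scott}, every non-trivial finitely generated subgroup of $\pi_1(N)$ is the fundamental group of a compact, orientable, aspherical $3$-manifold whose boundary is non-empty and contains no spheres. Such a subgroup has Euler characteristic $\chi\le0$, and has a presentation of deficiency $1-\chi$. A two-generator group of deficiency at least $2$ is free, by a theorem of Magnus \cite[Section 5.5]{mks}. Hence $\chi(\Lambda)=0$.

Let $N_0$ be the piece of the torus decomposition of $N$ which contains $\partial H$. By Thurston's hyperbolization theorem \cite{kapovich}, the interior of $N_0$ has a complete hyperbolic metric of infinite volume, in which the tori of $\partial N_0$ correspond to rank-two cusps. In particular every non-abelian finitely generated subgroup of $\pi_1(N_0)$ has $\chi<0$.

Every torus in $M$ bounds a solid torus, lies in a ball, or cuts off a cusp. It therefore separates $M$, and one of its sides is small. Since $N_0\cup H$ is connected and is not small, every component of $\overline{N-N_0}$ is small.

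Consider the Bass--Serre tree of the splitting of $N$ along the frontier of $N_0$, and let $\mathcal T$ be a minimal $\Lambda$-invariant subtree. If $\mathcal T$ is a vertex, the last paragraph shows that $\Lambda$ is conjugate into $\pi_1(N_0)$. Then $\chi(\Lambda)<0$, a contradiction. Otherwise $\mathcal T$ has no vertex of valence one, and $\mathcal T/\Lambda$ is a finite graph of groups. By free indecomposability its edge groups are $\ZZ$ or $\ZZ^2$. Its vertex groups are therefore non-trivial and finitely generated, and $\chi(\Lambda)$ is the sum of their Euler characteristics. The group of a vertex of type $N_0$ meets two distinct maximal parabolic subgroups of $\pi_1(N_0)$ non-trivially, so it is non-abelian. Again we get $\chi(\Lambda)<0$.
\end{proof}

For $R>0$ and $t\ge0$, set
$$A_R(t)=2\pi\big(\cosh((R-t)_+)-1\big).$$

\begin{proposition}\label{disk}
Let $\sigma$ be a closed geodesic polygon in $\HH^3$ with $L\geq3$ sides and length at most $\ell$. Suppose that $R>0$ satisfies
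\begin{equation}\label{radius}
\cosh R\ge\frac L\pi\arccos\frac{\cos(\pi/L)}{\cosh(\ell/2L)}\qquad\text{or}\qquad\sinh R\ge\frac\ell{2\pi}.
\end{equation}
Then there are a (possibly degenerate) convex polygon $\Pi\subset\HH^2$ and a $1$-Lipschitz map $\Pi\to\HH^3$ whose boundary curve is $\sigma$, such that for every $t>0$ the set $\Pi_t=\{p\in\Pi:\dist(p,\partial\Pi)\ge t\}$ has area at most $A_R(t)$.
\end{proposition}

\begin{proof}
Reshetnyak's majorization theorem \cite{resh} provides the map, with $\Pi$ having the same side lengths as $\sigma$. The area of $\Pi$ is at most that of the regular $L$-gon of perimeter $\ell$ (a theorem of Bezdek; see \cite[Theorem 1]{dg}), and at most that of the round disk of perimeter $\ell$. So either inequality in (\ref{radius}) gives $\area\Pi\le2\pi(\cosh R-1)$.

Suppose that $\Pi_t$ is non-empty and has the area of a disk of radius $a\ge0$. By the isoperimetric inequality for neighborhoods in $\HH^2$ \cite[Chapter 2]{bz}, its $t$-neighborhood has at least the area of a disk of radius $a+t$. This neighborhood lies in $\Pi$, and hence $a+t\le R$.
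\end{proof}

\section{The volume estimate}\label{volume section}

This section is devoted to Theorem \ref{volume}. Let $x$, $y$, $\Gamma$ and $P$ be as in its statement, and let $(\mu,V)$ be either $(0.62,\,1.014)$ or $(0.78,\,3)$. Set $M=\HH^3/\Gamma$ and $c=\cosh\mu$. Assume, with a view to a contradiction, that $\vol M\ge V$.

By Theorem \ref{known}(1), $M$ has finite volume, so that $\Gamma$ is not free. Let $L$ be the least length of a relation between $x$ and $y$. Proposition \ref{nine} gives $L\ge9$.

\begin{para}
For $g\in\Gamma$ set $F_g(z)=\cosh d(z,gz)$. Since $x$ and $y$ have no common fixed point at infinity, $F_x+F_y$ attains its minimum at some $Q\in\HH^3$. Write $d_g=d(Q,gQ)$, name the generators so that $d_x\ge d_y$, and define $\lambda$ and $d_0>0$ by
$$\lambda=\cosh d_0=\tfrac12(\cosh d_x+\cosh d_y).$$
Then $\lambda\le c$. In the hyperboloid model we have $\cosh d(z,z')=-\langle z,z'\rangle$, and the linear operator $x+\bar x+y+\bar y$ is self-adjoint. The fact that $Q$ is a critical point therefore gives
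\begin{equation}\label{harmonic}
xQ+\bar xQ+yQ+\bar yQ=4\lambda Q.
\end{equation}
Let $\widetilde G$ be the union of the $\Gamma$-translates of the segments $[Q,xQ]$ and $[Q,yQ]$, and let $G$ be its image in $M$. I will write $\rho$ both for the distance to $\widetilde G$ in $\HH^3$ and for the distance to $G$ in $M$.
\end{para}

It may happen that $d_x>\mu$. The first lemma shows that this is almost entirely offset by the resulting decrease in $d_y$ and $\lambda$. Set
$$\ell_L=L\mu+\frac{(\sqrt{L-4}-2)^2}{1+\coth\mu}.$$

\begin{lemma}\label{base}
We have
\begin{enumerate}
\item $(L-4)d_x+4d_y\le\ell_L$,
\item $(\lambda/c)^4\cosh(d_x/2)\le1.007\cosh(\mu/2)$, and
\item $(\lambda/c)^4\cosh(d_x-d_0)\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $d_x\le\mu$, then (1) and (2) are clear, and (3) holds because $\lambda\cosh(d_x-d_0)\le\cosh d_x$. Suppose that $d_x>\mu$. Then $d_y<\mu$ and $P\ne Q$. Define positive numbers by
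$$\delta=d_x-\mu,\quad\delta'=\mu-d_y,\quad E=\cosh d_x-c,\quad E'=c-\cosh d_y.$$

Parametrize the geodesic from $Q$ to $P$ by arclength $t$, and put $q=e^{2d(Q,P)}$. Taking this geodesic to be the vertical axis in upper half-space, we see that along it each $F_g$ has the form $m+Be^{2t}+B'e^{-2t}$ with $B,B'\ge0$. Thus $F_g(P)-F_g(Q)=B(q-1)-B'(1-q^{-1})$, which is bounded below both by $(B-B')(q-1)$ and by $(B-B')(1-q^{-1})$. The derivatives of $F_y$ and $F_x$ at $t=0$ are $2\omega$ and $-2\omega$ for some $\omega$. Hence
$$E\le\omega(1-q^{-1})\qquad\text{and}\qquad E'\ge\omega(q-1).$$
In particular $\omega>0$. As displacement functions are $2$-Lipschitz, $\omega\le\sinh d_y$. We obtain
\begin{equation}\label{tradeoff}
\frac1E-\frac1{E'}\ge\frac1{\sinh d_y}\ge\frac1{\sinh d_0}\ge\frac1{\sinh\mu}.
\end{equation}
Thus $E'>E$, and so $\delta'>\delta$.

Now
$$\frac{2\sinh\mu}E=\coth\frac\delta2-\coth\Big(\mu+\frac\delta2\Big),\qquad
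\frac{2\sinh\mu}{E'}=\coth\frac{\delta'}2+\coth\Big(\mu-\frac{\delta'}2\Big).$$
Since $\coth$ is convex and decreasing, (\ref{tradeoff}) gives $\coth(\delta/2)-\coth(\delta'/2)\ge2k$, where $k=1+\coth\mu$. Since $\coth t-1/t$ is increasing, $1/\delta\ge1/\delta'+k$. By the Cauchy--Schwarz inequality,
$$(L-4)\delta\le\frac{L-4}{1/\delta'+k}\le4\delta'+\frac{(\sqrt{L-4}-2)^2}k.$$
This is (1).

Put $\Delta=c-\lambda=(E'-E)/2$, so that $(\lambda/c)^4\le e^{-4\Delta/c}$. By (\ref{tradeoff}), $E^2\le EE'\le2\Delta\sinh d_0\le 2\Delta\sinh\mu$. Hence
$$\log\frac{(\lambda/c)^4\cosh(d_x/2)}{\cosh(\mu/2)}\le\frac E{2(1+c)}-\frac{2E^2}{c\sinh\mu}\le\frac{c\sinh\mu}{32(1+c)^2}<0.0067,$$
which proves (2).

Finally, put $u=d_x-d_0$. We have $\sinh d_0\sinh u\le\cosh d_x-\lambda=(E+E')/2$, and the square of the right side is $EE'+\Delta^2$. Since $\lambda>(1+c)/2$, we have $\Delta<(c-1)/2$ and $\sinh^2d_0>c-1>0.198$. Therefore
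$$\sinh^2u\le\Delta\Big(\frac2{\sinh d_0}+\frac\Delta{\sinh^2d_0}\Big)\le5\Delta.$$
Thus $\log\cosh u\le5\Delta/2\le4\Delta/c$, which proves (3).
\end{proof}

\begin{para}\label{polys}
Define polynomials $\Phi_n(t)$ by
$$\Phi_0=0,\quad\Phi_1=1,\quad\Phi_2=1+t,\quad\Phi_3=1+4t,\quad\Phi_{n+2}=4t\Phi_n-3\Phi_{n-2}\quad(n\ge2).$$
For $t\ge1$ and $n\ge1$, induction shows that the ratio $\Phi_{n+2}(t)/\Phi_n(t)$ is at least $3$, increases with $t$, and decreases when $n$ is replaced by $n+2$. With $a=4t$ we have
$$\Phi_9=a^4+a^3-9a^2-6a+9,\qquad\Phi_{10}=(1+t)(a^4-9a^2+9).$$
So $\Phi_n(t)/t^4$ is increasing on $[1,3/2]$ for $n=9$ and $n=10$, and hence for every $n\ge9$. In particular
\begin{equation}\label{fourth}
\Phi_L(\lambda)\le(\lambda/c)^4\,\Phi_L(c).
\end{equation}
Set
$$N_L=\Phi_L(1),\qquad b_L=\begin{cases}\Phi_L(c)/N_L&\text{if $L$ is even,}\\ 1.007\cosh(\mu/2)\,\Phi_L(c)/N_L&\text{if $L$ is odd.}\end{cases}$$
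For $C\ge1$ set
\begin{align*}
\Psi(C)&=\int_{\HH^3}(C-\cosh d(z,Q))_+\,dz=4\pi\int_1^C(C-t)\sqrt{t^2-1}\,dt\\
&=\frac{2\pi}3\Big((C^2+2)\sqrt{C^2-1}-3C\arccosh C\Big).
\end{align*}
The second integral shows that $\Psi(C)\le2\pi C^3/3$.
\end{para}

\begin{lemma}\label{packing}
For all $b\ge b_L$ and $T>0$ we have
$$N_L\,b\int_M(\cosh T-\cosh\rho)_+\le\Psi(b\cosh T).$$
\end{lemma}

\begin{proof}
Fix $z\in\HH^3$. I claim that there is a set $S$ of $N_L$ distinct elements of $\Gamma$ such that
\begin{equation}\label{cluster}
\sum_{\gamma\in S}\cosh d(z,\gamma Q)\le N_Lb_L\cosh\rho(z).
\end{equation}
After translating $z$, we may assume that a point of $\widetilde G$ nearest to $z$ lies on $[Q,s_0Q]$, where $s_0\in\{x,\bar x,y,\bar y\}$, at distance $u\le d_{s_0}/2$ from $Q$. On the Cayley tree of the free group on $x$ and $y$, define $f(w)=\cosh d(z,wQ)$. Then $f(1)=\cosh\rho(z)\cosh u$, and if $u>0$ we also have $f(s_0)=\cosh\rho(z)\cosh(d_{s_0}-u)$. By (\ref{harmonic}), the sum of $f$ over the four neighbors of any vertex $w$ is $4\lambda f(w)$.

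Fix a letter $s$, to be chosen below. Let $S_{2m+1}$ be the set of vertices within distance $m$ of $1$, let $S_{2m+2}$ be the set of vertices within distance $m$ of $\{1,s\}$, and let $S_0=\emptyset$. For $n\ge2$, a vertex of $S_{n-2}$ has four neighbors in $S_n$, a vertex of $S_{n+2}-S_{n-2}$ has one, and the other vertices have none. Hence
$$4\lambda\sum_{S_n}f=\sum_{S_{n+2}}f+3\sum_{S_{n-2}}f.$$
By induction,
$$\sum_{S_L}f=\Phi_L(\lambda)f(1)\quad(L\text{ odd}),\qquad\sum_{S_L}f=\Phi_L(\lambda)\frac{f(1)+f(s)}{1+\lambda}\quad(L\text{ even}).$$
The same calculation for a constant function shows that $S_L$ has $N_L$ elements. Since $S_L$ has diameter $L-1$, it maps injectively to $\Gamma$. Let $S$ be its image.

If $L$ is odd, (\ref{cluster}) follows from (\ref{fourth}) and Lemma \ref{base}(2), since $u\le d_x/2$. Suppose that $L$ is even, and put $u_0=d_x-d_0$. If $u\le u_0$, choose $s$ so that $f(s)\le\lambda f(1)$. If $u>u_0$, choose $s=s_0$ and note that
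$$\cosh u+\cosh(d_{s_0}-u)\le\cosh u_0+\cosh(d_{s_0}-u_0)\le\cosh u_0+\lambda.$$
In both cases $f(1)+f(s)\le(1+\lambda)\cosh u_0\cosh\rho(z)$. Now (\ref{cluster}) follows from (\ref{fourth}) and Lemma \ref{base}(3).

With $C=b\cosh T$, the claim gives
$$\sum_{\gamma\in\Gamma}(C-\cosh d(z,\gamma Q))_+\ge N_L\,b\,(\cosh T-\cosh\rho(z))_+$$
for every $z$. The integral of the left side over a fundamental domain is $\Psi(C)$.
\end{proof}

To use Lemma \ref{packing} we must show that much of the volume of $M$ lies near $G$. Let $W(t)$ denote the volume of $\{\rho\le t\}\subset M$. Call $R$ {\it admissible} if it satisfies (\ref{radius}) with $\ell=\ell_L$.

\begin{lemma}\label{profile}
The function $W$ is locally Lipschitz, and $W(t)/\sinh^2t$ is non-increasing. If $R$ is admissible, then for almost every $t>0$ we have
$$W(t)+\tfrac12W'(t)\ge V-A_R(t).$$
\end{lemma}

\begin{proof}
By (\ref{harmonic}), a combination with positive coefficients of the unit vectors at $Q$ pointing to $xQ$, $\bar xQ$, $yQ$ and $\bar yQ$ vanishes. So if $Q$ is a point of $\widetilde G$ nearest to $z\neq Q$, then $[Q,z]$ is perpendicular to all four. The same perpendicularity is automatic at interior points of the segments. Hence the points of $M$ having a given point of $G$ as a nearest point form a null set. After removing finitely many points, $G$ is a disjoint union of open geodesic arcs. For a unit normal vector $n$ to these arcs, let $\tau(n)$ be the time up to which the geodesic in the direction $n$ minimizes the distance to $G$. Almost every point of $M$ lies on exactly one minimizing segment, so cylindrical coordinates give
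$$W(t)=\int\tfrac12\sinh^2\big(\min(t,\tau(n))\big)\,dn.$$
The first sentence of the lemma follows.

A relation of length $L$ traces out a closed polygon in $\widetilde G$. Its length is at most $\ell_L$, by Proposition \ref{nine} and Lemma \ref{base}(1). Let $\phi:\Pi\to M$ be the projection of the map given by Proposition \ref{disk}, and let $X=\phi(\Pi)\supset G$. By Proposition \ref{complement}, each component of the preimage of $M-X$ in $\HH^3$ has an abelian stabilizer. This stabilizer fixes a point at infinity, and so it preserves the gradient of the corresponding Busemann function. Thus $M-X$ carries a unit vector field of divergence $2$. Integration by parts gives
\begin{equation}\label{cheeger}
2\int_Mg\le\int_M|\nabla g|
\end{equation}
for every Lipschitz function $g\ge0$ with compact support in $M-X$. Since $M$ has finite volume, we may cut off in the cusps and replace $g$ by $(g-\epsilon)_+$ to see that (\ref{cheeger}) holds for every bounded Lipschitz function $g\ge0$ vanishing on $X$.

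Fix $t>0$, and let $Z=\phi(\Pi_t)$. Since $\rho<t$ on $X-Z$, we may apply (\ref{cheeger}) to
$$g=\min\big(1,(\rho-t)_+/\delta\big)\cdot\min\big(1,\dist(\cdot,Z)/\epsilon\big),$$
where the second factor is $1$ if $Z=\emptyset$. If $Z_\epsilon$ is the $\epsilon$-neighborhood of $Z$, we get
$$2\int_Mg\le\frac{W(t+\delta)-W(t)}\delta+\frac{\vol Z_\epsilon}\epsilon.$$
The Minkowski content of a Lipschitz image of a compact planar set equals its two-dimensional Hausdorff measure \cite[3.2.39]{federer}. So as $\epsilon\to0$ the last term tends to $2\area Z\le2A_R(t)$. Letting $\delta\to0$ then gives $2(\vol M-W(t))\le W'(t)+2A_R(t)$ wherever $W'(t)$ exists.
\end{proof}

\begin{para}
Define constants as follows.
$$\begin{array}{cc|cc|cccc}
\mu&V&h&\eta&\alpha_1&\alpha_2&\alpha_3&\alpha_4\\ \hline
0.62&1.014&0.34&0.4&0.2900&0.3320&0.0163&0.4316\\
0.78&3&0.7&0.2&0.6957&1.3042&0.0639&0.9312
\end{array}$$
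For $R>h$ set
$$J(R)=\alpha_1e^R-\alpha_2e^{-R}-\alpha_3e^{-3R}-\alpha_4\,e^{h-R}\tanh\frac{R-h}2.$$
\end{para}

\begin{lemma}\label{key}
If $R>h$ is admissible and $b\ge b_L$, then
\begin{equation}\label{final}
N_L\,b\,J(R)\le\Psi\big(b\cosh(R+\eta)\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $r=R-h$, $T=R+\eta$ and $v=V-A_R(r)=V-2\pi(\cosh h-1)$. By Lemma \ref{profile} we have $W'(t)\le2W(t)\coth t$ almost everywhere, and so $(1+\coth t)W(t)\ge V-A_R(t)$. By continuity this holds at $t=r$, and therefore $W(r)\ge ve^{-r}\sinh r$.

Define $W_0(t)=ve^{-r}\sinh^2t/\sinh r$ for $t\le r$, and continue $W_0$ for $t\ge r$ as the solution of $W_0+\frac12W_0'=V-A_R$. Lemma \ref{profile} gives $W\ge W_0$. Hence
$$\int_M(\cosh T-\cosh\rho)_+=\int_0^TW(t)\sinh t\,dt\ge\int_0^TW_0(t)\sinh t\,dt.$$
By Lemma \ref{packing}, it suffices to show that the last integral is at least $J(R)$.

Solving the differential equation, we find that $W_0(t)=V-Ke^{-2t}$ for $t\ge R$, where
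$$K=\Big(V-\frac v2\Big)e^{2r}+\frac v2+\frac{2\pi}3(1-e^{-h})^3e^{2R}.$$
The function $\psi(t)=e^t-e^{-t}/3$ satisfies $\psi-\psi'/2=\sinh$, so that
$$\int_r^TW_0(t)\sinh t\,dt=\int_r^T(V-A_R)\psi\,dt-\tfrac12\big[W_0\psi\big]_r^T.$$
Adding the integral over $[0,r]$ gives
\begin{align*}
\int_0^TW_0(t)\sinh t\,dt={}&V\cosh T+K\Big(\frac{e^{-T}}2-\frac{e^{-3T}}6\Big)\\
&-\Big(V-\frac v3\Big)e^r-\frac{V+v}3e^{-r}-\frac{2v}3e^{-r}\tanh\frac r2\\
&-\pi e^R\int_0^h(1-e^{-t})^2dt+\frac\pi3e^{-R}\int_0^h(e^t-1)^2dt.
\end{align*}
This has the same form as $J(R)$. To five decimal places its four coefficients are
\begin{align*}
&0.29008,\quad0.33192,\quad0.01625,\quad0.43155&&\text{if }\mu=0.62,\\
&0.69577,\quad1.30414,\quad0.06388,\quad0.93115&&\text{if }\mu=0.78.
\end{align*}
In each case the first exceeds $\alpha_1$, and the others are less than $\alpha_2$, $\alpha_3$ and $\alpha_4$.
\end{proof}

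\begin{proof}[Proof of Theorem \ref{volume}]
I will show that (\ref{final}) fails, for suitable $b$ and $R$, whatever the value of $L\ge9$.

Small values of $L$ are covered by the following table. In each row $b$ is $b_L$ rounded up, and $R$ is the least solution of the first inequality in (\ref{radius}), with $\ell=\ell_L$, rounded up. The column for $J(R)$ gives lower bounds, and the next column gives upper bounds.
$$\begin{array}{c|r|r|c|c|c|r}
\mu&L&b\ \ &R&J(R)&\Psi(b\cosh(R+\eta))/(bJ(R))&N_L\\ \hline
0.62&9&2.700&0.779&0.417&159&161\\
&10&3.001&0.857&0.475&224&242\\ \hline
0.78&9&4.384&0.931&1.161&154&161\\
&10&5.131&1.018&1.344&234&242\\
&11&6.741&1.102&1.534&456&485\\
&12&7.901&1.182&1.730&694&728\\
&13&10.394&1.258&1.930&1338&1457\\
&14&12.188&1.331&2.135&2039&2186\\
&15&16.041&1.400&2.342&3914&4373\\
&16&18.812&1.466&2.553&5945&6560
\end{array}$$
In every row the last two entries contradict (\ref{final}).

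For larger $L$ take $b=b_L$ and $R=R_L:=\arcsinh(\ell_L/2\pi)$. Since $\Psi(C)\le2\pi C^3/3$, it is enough to prove that $q_L\Theta(R_L)>2\pi/3=2.094\ldots$, where
$$q_L=\frac{N_L}{b_L^2e^{2R_L}},\qquad\Theta(R)=\frac{e^{2R}J(R)}{\cosh^3(R+\eta)}.$$
The function $e^{-2r}\tanh(r/2)$ decreases for $r\ge1/2$, so that $e^{-R}J(R)$ increases for $R\ge h+1/2$. The function $e^R/\cosh(R+\eta)$ also increases. Hence $\Theta$ is increasing on the part of $[h+1/2,\infty)$ where it is positive.

By \ref{polys}, and because $e^R/\sinh R$ is decreasing, for $L\geq9$ we have
$$\frac{N_{L+2}}{N_L}\ge3,\qquad\frac{b_{L+2}}{b_L}\le\beta:=\frac13\max\Big(\frac{\Phi_{11}(c)}{\Phi_9(c)},\frac{\Phi_{12}(c)}{\Phi_{10}(c)}\Big),\qquad e^{R_{L+2}-R_L}\le\frac{\ell_{L+2}}{\ell_L}.$$
Thus $q_{L+2}\ge q_L$ whenever $\beta\,\ell_{L+2}/\ell_L\le\sqrt3$. Note also that
$$\ell_{L+2}-\ell_L\le2\mu+\frac2{1+\coth\mu}.$$

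{\bf Case I: $\mu=0.62$ and $L\ge11$.} Here $\beta<1.352$, $\ell_L>6.968$ and $\ell_{L+2}-\ell_L<1.951$. So $\ell_{L+2}/\ell_L<1.28$, and $1.352\cdot1.28<\sqrt3$. Since $q_{11}>5.4$ and $q_{12}>5.6$, we have $q_L>5.4$ for all $L\ge11$. Moreover $R_L>0.95$ and $\Theta(0.95)>0.42$. Hence $q_L\Theta(R_L)>2.2$.

{\bf Case II: $\mu=0.78$ and $L\ge17$.} Here $\beta<1.545$. For $L\ge20$ we have $\ell_{L+2}/\ell_L<1.12$: this is checked directly for $L=20,21,22$, while for $L\ge23$ we have $\ell_L>20$ and $\ell_{L+2}-\ell_L<2.35$. Now $1.545\cdot1.12<\sqrt3$, and $q_{17},\dots,q_{21}$ exceed $0.94$, $0.91$, $0.94$, $0.92$ and $0.95$ respectively. So $q_L>0.91$ for all $L\ge17$. Moreover $R_L>1.466$ and $\Theta(1.466)>2.32$. Hence $q_L\Theta(R_L)>2.11$.

In both cases (\ref{final}) fails, and therefore $\vol M<V$.
\end{proof}

\section{Proof of the main theorem}\label{proof section}

Let $(\mu,V)$ be $(0.62,\,1.014)$ or $(0.78,\,3)$, and suppose that $\mu$ is not a Margulis number for $M=\HH^3/\Gamma$. Then $\Gamma$ contains elements $x$ and $y$ to which Theorem \ref{volume} applies. Since $\HH^3/\langle x,y\rangle$ covers $M$, we have $\vol M<V$. For $\mu=0.78$ this is Assertion (2) of Theorem \ref{main}. For $\mu=0.62$ it shows that $M$ is one of the sixteen manifolds of Theorem \ref{known}. Then $\mu(M)\ge\mu_W>0.62$, a contradiction. This proves Assertion (1).

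Let $\mu_*$ be the minimum of $0.78$ and the optimal Margulis numbers of the fourteen non-compact manifolds of volume at most $3.07$. By Theorem \ref{known}(3) we have $\mu_*>\mu_W$. By Assertion (2), $\mu_*$ is a Margulis number for every non-compact orientable hyperbolic $3$-manifold. So a manifold not admitting $\mu_W$ as a Margulis number is closed and has volume less than $3$.

It remains to prove finiteness. I will show that any positive $\mu<\mu_*$ is a Margulis number for all but finitely many orientable hyperbolic $3$-manifolds. The argument is that of \cite{generic}, with a geometric limit in place of an algebraic one.

Suppose that $\mu$ fails to be a Margulis number for each of a sequence of pairwise non-isometric manifolds $M_j=\HH^3/\Gamma_j$. After conjugating, we may choose a point $P$ and non-commuting elements $x_j,y_j\in\Gamma_j$ which move $P$ a distance less than $\mu$. Pass to a subsequence so that $x_j\to x$ and $y_j\to y$, and so that the $\Gamma_j$ converge in the Chabauty topology to a closed subgroup $\Gamma_\infty$ of $\isomplus(\HH^3)$; see \cite[Chapter E]{bp}.

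No subsequence has non-trivial elements $g_j\in\Gamma_j$ tending to $1$. Otherwise J{\o}rgensen's inequality \cite{jor1} would force $g_j$ to commute with both $x_j$ and $y_j$ for large $j$, and then $x_j$ and $y_j$ would commute by \ref{facts}. It follows that $\Gamma_\infty$ is discrete. Applying the same remark to powers and to commutators, we see that $\Gamma_\infty$ is torsion-free, and that its elements $x$ and $y$ do not commute. Set $M_\infty=\HH^3/\Gamma_\infty$.

{\bf Case I: $M_\infty$ is closed.} By geometric convergence, $M_j$ is diffeomorphic to $M_\infty$ for large $j$. By Mostow rigidity these $M_j$ are all isometric, contrary to their choice.

{\bf Case II: $M_\infty$ is not closed.} Then $\mu_*$ is a Margulis number for $M_\infty$. This is impossible, since the non-commuting elements $x$ and $y$ move $P$ a distance at most $\mu<\mu_*$.

Taking $\mu=\mu_W$ completes the proof of Theorem \ref{main}.\qed

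\begin{remark}
The strictness of the minimum in Theorem \ref{known}(3) was used only to allow the choice $\mu=\mu_W$ in the last step. The weak inequality $\mu_*\ge\mu_W$ already gives finiteness for every $\mu<\mu_W$, for example for $\mu=0.7744$.
\end{remark}

\end{document}
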